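\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\Id}{{\mathbb I}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\Dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Compressible MHD without Magnetic Diffusion]
{Global Existence and Non-Uniqueness of Weak Solutions for
Three-Dimensional Compressible Magnetohydrodynamic Flows without
Magnetic Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
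\keywords{Compressible magnetohydrodynamics, zero resistivity, global weak
solutions, large data, non-uniqueness, large-time behavior.}
\subjclass[2020]{35Q35, 35D30, 76W05.}

\begin{document}

\begin{abstract}
The three-dimensional equations of viscous compressible magnetohydrodynamics
with zero magnetic diffusivity are studied in a periodic box, for every
adiabatic exponent $\gamma>1$. Global weak solutions with bounded energy and
finite dissipation are constructed for smooth data of any size, provided the
density is positive and the field is nonzero almost everywhere. They obey the
energy inequality after an arbitrarily short initial interval, and up to an
arbitrarily small error on that interval. For a set of data that is dense in
the energy space, there are uncountably many global weak solutions obeying the
energy inequality at all times. Such solutions need not relax to an
equilibrium.
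\end{abstract}

\maketitle

\section{Introduction}

Magnetohydrodynamics (MHD) treats a conducting fluid and the magnetic field it
carries as one coupled system. For a viscous isentropic gas in three dimensions
the equations are
\begin{equation}\label{mhd}
\begin{cases}
\rho_t+\Dv(\rho u)=0,\\
(\rho u)_t+\Dv(\rho u\otimes u)+\na p
 =(\na\times H)\times H+\mu\Delta u+(\lambda+\mu)\na\Dv u,\\
H_t-\na\times(u\times H)=\nu\Delta H,\qquad \Dv H=0 .
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the magnetic field
$H$. The pressure is $p=a\rho^\gamma$ with $a>0$ and $\gamma>1$, and the
viscosities are constants with $\mu>0$ and $2\mu+3\lambda\ge0$. In a hot plasma
the magnetic diffusivity $\nu$ is very small and is commonly neglected; the
field lines are then frozen into the fluid. This paper is about that case.
Throughout, $\nu=0$, the variable $x$ ranges over $\T^3=\R^3/\mathbb Z^3$, and
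\begin{equation}\label{ic}
(\rho,u,H)|_{t=0}=(\rho_0,u_0,H_0).
\end{equation}

For $\nu>0$ and $\gamma>3/2$, Hu and Wang \cite{HW} obtained global finite
energy weak solutions with large data in a bounded domain and showed that they
tend to a state of rest; see also \cite{DF}. They build on the Navier--Stokes
theory of Lions \cite{Li} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP},
whose range of exponents has lately been enlarged \cite{HPZ,LZ}. The diffusivity
is essential in \cite{HW}, since it makes $H$ compact in $L^2$. When $\nu=0$ the
Maxwell stress is merely bounded in $L^1$. Global solutions with large data
are then known in one dimension \cite{JZ}, and for plane flows with a
perpendicular field \cite{LS,LKS}, where $H$ is a scalar that behaves like a
second density. Results for general flows are perturbative and rely on a
background field \cite{WW,TW,WZ}. Convex integration has produced weak solutions
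of incompressible \cite{BBV,LZZ}, inviscid compressible \cite{FL} and
hypo-dissipative compressible \cite{LQ} MHD. As far as we know, it has not
produced solutions of \eqref{mhd} with finite viscous dissipation.

Our goal is a large-data theory for \eqref{mhd} with $\nu=0$ in the energy
class. Instead of passing to a weak limit in the Maxwell stress, we let the
field itself absorb the error of an approximate solution. A circularly polarized
wave of amplitude $\beta$ and direction $e$ has mean Maxwell stress
$\frac12\beta^2e\otimes e$. We show that such waves can be generated in thin
material tubes by a velocity that is arbitrarily small in $H^1$. The waves are
Nash's spirals \cite{Na}, the use of subsolutions follows \cite{DS}, and the
tubes are related to Mikado and intermittent flows \cite{DaS,BV}. The idea of
keeping the induction equation exact by pushing the field forward with
diffeomorphisms comes from Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas
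\cite{EPP1,EPP2}; see also \cite{GS}.

These waves can push but cannot pull. We therefore need global \emph{smooth}
approximate solutions whose error is the divergence of a \emph{positive} matrix
field that is small in $L^1$, uniformly in time. Such a stress can limit the
rate of compression, but gives no direct bound on the rate of expansion. Two
observations show that the one-sided bound suffices. First, it propagates the
$H^1$ norm of $(\rho,H)$ outside the region where the fluid has expanded
strongly, and over a short time that region is small enough to be covered by an
artificial pressure. Second, the cubic term in Hoff's estimate \cite{Ho} has a
favorable sign modulo a null Lagrangian, once a small part of the bulk stress
has been removed.

Section 2 contains the definitions and the main results. Section 3 treats the
density, the field and the error stress for a given velocity. The approximate
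solutions are built in Section 4 and are turned into exact solutions in
Section 5. Section 6 concerns large times.

\section{Main Results}

Integrals without a domain are over $\T^3$, and $\|\cdot\|_q$ is the norm of
$L^q(\T^3)$. We write $\dot f=f_t+u\cdot\na f$, $(\na u)_{ij}=\partial_ju_i$,
$\D u=\frac12(\na u+\na u^\top)$, and
\[
\sigma=\big(p+\tfrac12|H|^2\big)\Id-H\otimes H,\qquad
\Ss(u)=2\mu\D u+\lambda(\Dv u)\Id,\qquad Lu=-\Dv\Ss(u).
\]
The momentum equation becomes $\rho\dot u+\Dv\sigma+Lu=0$. Put
\begin{gather*}
E(t)=\int\Big(\frac12\rho|u|^2+\frac{a}{\gamma-1}\rho^\gamma+\frac12|H|^2\Big),\\
\E(t)=E(t)+\int_0^t\big(\mu\|\na u\|_2^2+(\lambda+\mu)\|\Dv u\|_2^2\big)\,ds .
\end{gather*}
For smooth functions the continuity and induction equations alone give
\begin{equation}\label{en}
\frac{dE}{dt}=\int(\rho\dot u+\Dv\sigma)\cdot u ,
\end{equation}
so $\E$ is constant along smooth solutions. A \emph{global weak solution} of
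\eqref{mhd}--\eqref{ic} is a triple with the following properties:
\begin{itemize}
\item $\rho\ge0$, $u\in L^2_{loc}([0,\infty);H^1)$, and $\E$ is bounded on
$[0,\infty)$;
\item $\rho\in C([0,\infty);L^1)$,
$\rho u\in C([0,\infty);L^{2\gamma/(\gamma+1)}_{weak})$ and
$H\in C([0,\infty);L^2_{weak})$, with initial values $\rho_0$, $\rho_0u_0$, $H_0$;
\item \eqref{mhd} holds in distributions, with
$\na p-(\na\times H)\times H$ read as $\Dv\sigma$;
\item $b(\rho)_t+\Dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\Dv u=0$ in distributions
whenever $b\in C^1([0,\infty))$ and $b'$ has compact support.
\end{itemize}
As in \cite{HW}, it is a \emph{finite energy weak solution} if also
$\E(t)\le E(0)$ for a.e.\ $t$. All the solutions constructed below satisfy
\begin{equation}\label{reg}
\begin{gathered}
\rho,u\in C([0,\infty)\times\T^3),\qquad\rho>0,\\
u\in C([0,\infty);H^1),\qquad H\in C([0,\infty);L^q)\quad(1\le q<2).
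\end{gathered}
\end{equation}

We call data \emph{regular} if they are smooth, $\rho_0>0$, $\Dv H_0=0$ and
$H_0\ne0$ a.e. The last condition holds for every real analytic field other
than zero.

\begin{Theorem}\label{T1}
Let $\gamma>1$ and $\varepsilon>0$, and let $(\rho_0,u_0,H_0)$ be regular data
of any size. Then \eqref{mhd}--\eqref{ic} with $\nu=0$ has a global weak
solution such that
\[
\E(t)\le E(0)+\varepsilon\quad\text{for all }t\ge0,\qquad
\E(t)\le E(0)\quad\text{for all }t\ge\varepsilon .
\]
\end{Theorem}

For a dense set of data the initial error disappears, and uniqueness fails.

\begin{Theorem}\label{T2}
Let $\gamma>1$. Consider the data for which \eqref{mhd}--\eqref{ic} with $\nu=0$
has uncountably many global finite energy weak solutions, each satisfying
\begin{equation}\label{sei}
\E(t)\le\E(s)\quad\text{for all }t\ge s,\text{ for }s=0\text{ and for a.e. }s>0 .
\end{equation}
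The triples $(\rho_0,\sqrt{\rho_0}\,u_0,H_0)$ formed from these data are dense
in the energy space
$\{\rho\in L^\gamma:\rho\ge0\}\times L^2\times\{H\in L^2:\Dv H=0\}$.
\end{Theorem}

The relaxation proved in \cite{HW} for $\nu>0$ fails for $\nu=0$.

\begin{Theorem}\label{T3}
Let $\gamma>1$ and let $(\rho_s,0,H_s)$ be regular; it need not be an
equilibrium. There is a global finite energy weak solution satisfying
\eqref{sei} such that, as $t\to\infty$,
\[
(\rho,u)\to(\rho_s,0)\ \text{uniformly},\qquad
H\to H_s\ \text{in }L^q\text{ for }q<2,\text{ but not in }L^2 .
\]
\end{Theorem}

\begin{Remark}
We do not prove that $\varepsilon=0$ is allowed in Theorem \ref{T1}, nor do we
treat every datum of finite energy or a domain with boundary. If a classical
solution exists on $[0,T]$, one may apply Theorem \ref{T1} at time $T$. The
error is then confined to $(T,T+\varepsilon)$.
\end{Remark}

The proofs rest on the approximation problem
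\begin{equation}\label{sub}
\rho\dot u+\Dv\sigma+Lu+\Dv R=0,\qquad R=R^\top>0,
\end{equation}
with the continuity and induction equations left unchanged. We solve it with
$\int\tr R$ small. We then remove $R$ and convert $\int\tr R$ into magnetic
energy.

\section{The Solvability of the Density, the Field and the Stress}

Let $u$ be smooth on $I\times\T^3$, $I=[t_0,t_1]$, with flow $X_t$. The
continuity and induction equations are solved by
\[
\rho(t)\circ X_t=\frac{\rho(t_0)}{\det\na X_t},\qquad
H(t)\circ X_t=\frac{\na X_t\,H(t_0)}{\det\na X_t},
\]
so regular data stay regular. We call such a triple a \emph{motion} if its data
are regular and $\int\rho u$ is constant. Its \emph{residual}
$F=\rho\dot u+\Dv\sigma+Lu$ has mean zero, and
\begin{equation}\label{work}
\frac{d\E}{dt}=\int F\cdot u .
\end{equation}
A \emph{piecewise motion} is continuous in time and is a motion on each interval
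of a locally finite partition. A \emph{subsolution} is a motion together with a
smooth $R$ satisfying \eqref{sub}.

If $\Psi_t$ is a smooth family of orientation preserving diffeomorphisms of
$\T^3$, the \emph{push-forward}
\begin{equation}\label{push}
\hat\rho\circ\Psi=\frac{\rho}{\det\na\Psi},\qquad \hat u\circ\Psi=\dot\Psi,\qquad
\hat H\circ\Psi=\frac{\na\Psi\,H}{\det\na\Psi}
\end{equation}
again solves the continuity and induction equations, because its trajectories
are $\Psi_t\circ X_t$. Moreover
\begin{equation}\label{push2}
(\partial_t+\hat u\cdot\na)(f\circ\Psi^{-1})=\dot f\circ\Psi^{-1},\qquad
\int\hat\rho\hat u=\int\rho\dot\Psi .
\end{equation}
Thus any smooth $v$ with $v(0)=u_0$ \emph{generates} a motion with given regular
data. One transports $\rho_0,H_0$ by $v$ and pushes forward by $x+c(t)$, where
$c(0)=0$ and $c'\int\rho_0=\int\rho_0u_0-\int\rho v$.

The \emph{rate of compression} of a smooth field $v$ is
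\[
\al(v)=\min\{\al:\ \D v\ge-\al\Id\text{ on }\T^3\}.
\]
It is sublinear and translation invariant, and it is non-negative because
$\int\Dv v=0$. Let $\M$ be the set of smooth $\varphi$ with $\int\varphi=0$ and
$\al(\varphi)\le1$.

\begin{Lemma}\label{Lmon}
The set $\M$ is bounded in $L^\infty$ and precompact in $L^2$.
\end{Lemma}

\begin{proof}
Since $\D\varphi+\Id\ge0$ has trace $\Dv\varphi+3$, we have
$\|\D\varphi\|_1\le C$. By the identity
$\Delta\varphi=2\Dv\D\varphi-\na\tr\D\varphi$, the field $\varphi$ is the
convolution of $\D\varphi$ with a fixed integrable kernel. So $\M$ is precompact
in $L^1$. Next, $(\varphi(y)-\varphi(x))\cdot(y-x)\ge-|y-x|^2$. If $|y-x|\le1$
and $y-x$ makes an angle at most $\pi/3$ with $\varphi(x)$, this gives
$|\varphi(y)|\ge\frac12|\varphi(x)|-1$. Integration over these $y$ bounds
$|\varphi(x)|$. Interpolation completes the proof.
\end{proof}

In particular $\|u\|_\infty\le C(1+\al(u))$ along a motion, where $C$ depends
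only on the total mass and momentum.

\begin{Lemma}\label{Ltr}
Given a motion on $I$, let $w_t+\Dv(wu)=0$ with $w(t_0)=1$, and put
\[
\mathcal A(t)=\int_{t_0}^t\al(u)\,ds,\qquad
\Z=\int w\big(|\na\rho|^2+|\na w|^2+|\na H|^2\big).
\]
Then
\begin{gather}
w\le e^{3\mathcal A},\qquad \rho\le e^{3\mathcal A}\|\rho(t_0)\|_\infty,\qquad
|H|\le e^{2\mathcal A}\|H(t_0)\|_\infty,\label{sup}\\
\|(1-w)_+\|_2\le\int_{t_0}^t\|\Dv u\|_2\,ds,\label{vol}\\
\Z'\le 8\al(u)\Z+C\Z^{1/2}\|\na^2u\|_2,\label{grad}
\end{gather}
where $C$ depends only on upper bounds for $w,\rho,|H|$.
\end{Lemma}

\begin{proof}
We have $-\Dv u\le3\al$ and $\D u-(\Dv u)\Id\le2\al\Id$. Since
$\dot\rho=-\rho\Dv u$ and $\dot H=(\na u-(\Dv u)\Id)H$, this proves \eqref{sup}.
Next,
\[
\frac{d}{dt}\int(1-w)_+^2=\int(1-w)_+(1+w)\Dv u\le2\|(1-w)_+\|_2\|\Dv u\|_2,
\]
which proves \eqref{vol}. Finally,
\begin{align*}
(\na\rho)^{\textstyle\cdot}&=-(\na u^\top+(\Dv u)\Id)\na\rho-\rho\na\Dv u,\\
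(\na H)^{\textstyle\cdot}&=(\na u-(\Dv u)\Id)\na H-\na H\,\na u+O(|H||\na^2u|),
\end{align*}
and $w$ behaves like $\rho$. Multiply by $\na\rho$ and $\na H$ respectively.
Only $\D u$ appears in the resulting quadratic forms, which are therefore at
most $4\al|\na\rho|^2$ and $3\al|\na H|^2$. Now \eqref{grad} follows from
$\frac d{dt}\int wf=\int w\dot f$.
\end{proof}

For $F$ of mean zero define
\[
[F]=\sup_{\varphi\in\M}\Big(-\int F\cdot\varphi\Big).
\]
By Lemma \ref{Lmon}, $[F]$ is Lipschitz continuous with respect to the $L^1$
norm. We also use the inverse divergence
$\mathcal RF=2\D\psi-(\Dv\psi)\Id$, where $\Delta\psi=F$. It is symmetric,
satisfies $\Dv\mathcal RF=F$, and is compact from $L^6$ to $C^0$. The next lemma
is a form of the duality between monotone maps and positive stresses;
compare \cite{CW}.

\begin{Lemma}\label{Lpos}
Given a motion on $I$ and a smooth function $m(t)>[F(t)]$, there is a smooth
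$R>0$ with $F+\Dv R=0$ and $\int\tr R=m(t)$.
\end{Lemma}

\begin{proof}
Fix $t$. For a continuous symmetric matrix field $A$, let $q(A)$ be $[F(t)]$
times the maximum over $\T^3$ of the largest eigenvalue of $A$. Then $q$ is
sublinear and dominates the linear functional
$\D\varphi\mapsto\int F(t)\cdot\varphi$. By the Hahn--Banach theorem this
functional extends to a matrix measure $R^t$ with $\int A:dR^t\le q(A)$. Thus
$\Dv R^t=-F(t)$. Taking $A\le0$ and $A=\pm\Id$ shows that $R^t\ge0$ and that its
trace has mass $[F(t)]$.

Mollify finitely many $R^t$ in $x$ and combine them by a fine partition of unity
in $t$. This gives a smooth $R_1\ge0$ for which $F+\Dv R_1$ and
$\int\tr R_1-[F]$ are uniformly as small as we please. Set
$R=R_1-\mathcal R(F+\Dv R_1)+b(t)\Id$, with $b$ fixed by $\int\tr R=m$. Then $b$
is close to $\frac13(m-[F])$, so $R>0$.
\end{proof}

\section{A Faedo--Galerkin Scheme with Positive Error Stress}

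The purpose of this section is to prove the following.

\begin{Proposition}\label{Papp}
Let $\eta>0$, and let $(\rho_0,u_0,H_0)$ be regular with $u_0$ a trigonometric
polynomial. There is a piecewise motion on $[0,1]$ with these data such that
$u(1)$ is a trigonometric polynomial and
\[
[F(t)]\le\eta,\qquad \E(t)\le E(0)+\eta\qquad(0\le t\le1).
\]
\end{Proposition}

\subsection{A modified viscous potential}
Let $K$ be large and $\theta=K^{-2}$. For $v\in H^1$ let $\pi(v)$ be the $L^2$
projection of $\Dv v$ onto the convex set $\{\pi\ge0,\ \int\pi\le\theta\}$. Thus
$\pi=(\Dv v-\Lambda)_+$ with a constant $\Lambda\ge0$, and $\int\pi=\theta$ if
$\Lambda>0$. Put
\[
V(v)=\frac\mu2\|\na v\|_2^2+\frac{\lambda+\mu}2\|\Dv v-\pi(v)\|_2^2,\qquad
P(v)=\int\pi(v)\Dv v .
\]
The second term of $V$ is a squared distance to a convex set. Hence it is convex
and has a Lipschitz derivative, and
\begin{equation}\label{Vp}
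V'(v)\varphi=\int Lv\cdot\varphi-(\lambda+\mu)\int\pi(v)\Dv\varphi .
\end{equation}
Also $P$ is locally Lipschitz on $H^1$, and
$\theta\Lambda\le P\le\|\Dv v\|_2^2$. Finally let
\[
B(v)=1+\|\na v\|_2^2+\al(v).
\]
The key lemma says that $V$ grows at most quadratically under free streaming.

\begin{Lemma}\label{Lbur}
Let $v$ be smooth. The solution of $\partial_sv_s+v_s\cdot\na v_s=0$, $v_0=v$,
is smooth while $s\al(v)<1$, and
\begin{equation}\label{bur1}
\al(v_s)\le\frac{\al(v)}{1-s\al(v)},\qquad
\frac d{ds}\|\na v_s\|_2^2\le\frac32\al(v_s)\|\na v_s\|_2^2 .
\end{equation}
There are $K_0,c,C>0$, depending only on $\mu,\lambda$, such that for $K\ge K_0$
\begin{equation}\label{bur2}
\frac d{ds}V(v_s)\le-cK^2P(v_s)^2+\frac{CK^2}{\log^2K}B(v_s)^2 .
\end{equation}
\end{Lemma}

\begin{proof}
The matrix $(\Id+s\na v)^{-1}$ has operator norm at most $(1-s\al(v))^{-1}$. So
$x+sv(x)$ is a diffeomorphism, and $v_s(x+sv(x))=v(x)$. At $x+sv(x)$ we have
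$s\na v_s=\Id-(\Id+s\na v)^{-1}$, which gives the first inequality.

From now on let $A=\na v_s$, $\al=\al(v_s)$, $Y=\|A\|_2^2$ and $P=P(v_s)$. We may
assume $\al>0$, since otherwise $v_s$ is constant. Write
$A\xi=D\xi+\omega\times\xi$, where $D$ is symmetric with eigenvalues
$d_i\ge-\al$.

\emph{(1) The Dirichlet integral.}
Since $\partial_sA+v_s\cdot\na A=-A^2$ and $\int\det A=0$,
\[
\frac{dY}{ds}=-\int Q(A),\qquad Q(A)=2A:A^2-|A|^2\tr A+3\det A .
\]
We have $A:A^2=\tr D^3+|\omega|^2\tr D-\omega\cdot D\omega$,
$|A|^2=|D|^2+2|\omega|^2$ and $\det A=\det D+\omega\cdot D\omega$. Therefore
\[
Q(A)=\sum_{\rm cyclic}d_1(d_1-d_2)(d_1-d_3)+\omega\cdot D\omega .
\]
By Schur's inequality the cyclic sum is non-negative for non-negative arguments.
Applying it to the numbers $d_i+\al$ gives $Q(A)\ge-\frac32\al|A|^2$. This proves
\eqref{bur1}.

\emph{(2) Large gradients are nearly of rank one.}
Let $j(A)=\frac12((\tr A)^2-\tr A^2)$. Then $j(A)=j(D)+|\omega|^2$, so
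$j(A+\al\Id)\ge0$. We claim that
\begin{equation}\label{llog}
\int_{\{|A|>K\al\}}j(A+\al\Id)\le\frac{CY}{\log K}.
\end{equation}
This is a variant of M\"uller's theorem \cite{Mu}. Let $O_\ell$ be the set where
the maximal function of $|A|$ exceeds $\ell$. There is a periodic field with
Lipschitz constant $C\ell$ that equals $v_s$ outside $O_\ell$ \cite{AF}. Since
$j$ of any periodic gradient has mean zero,
$\int_{O_\ell}j(A)\le C\ell^2|O_\ell|$. Also
$j(A+\al\Id)=j(A)+2\al\tr A+3\al^2$ and $|O_\ell|\le CY/\ell^2$. Hence for
$\al\le\ell\le K\al$ the left side of \eqref{llog} is at most
\[
\int_{O_\ell}j(A+\al\Id)\le C\ell^2|O_\ell|+C\al Y/\ell .
\]
Integrate against $d\ell/\ell$. The maximal theorem gives
$\int_0^\infty\ell|O_\ell|\,d\ell\le CY$, and \eqref{llog} follows.

If $|A|=1$, $D\ge0$ and $j(A)=0$, then $A=e\otimes e$ for a unit vector $e$, and
$Q(A)=1$. By compactness there are $c_0>0$ and $K_0$ such that, for $K\ge K_0$,
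\[
Q(A)\ge\tfrac12|A|^3\quad\text{on}\quad
S=\{|A|>K\al,\ j(A+\al\Id)\le c_0|A|^2\}.
\]
Split the integral defining $P$ into three parts, recalling that
$0\le\pi\le|\tr A|$ and $\int\pi\le\theta$. The part over $S$ is at most
$C(\theta\int_S|A|^3)^{1/2}$. The part over $\{|A|>K\al\}\setminus S$ is at most
$CY/\log K$, by \eqref{llog}. The rest is at most $C\min(K\al\theta,Y)$. Thus
$P^2\le C\theta\int_S|A|^3+CY^2/\log^2K+CK\theta\al Y$, and so
\begin{equation}\label{dY}
\frac{dY}{ds}\le-\frac12\int_S|A|^3+\frac32\al Y
\le-\frac{cP^2}{\theta}+\frac{CY^2}{\theta\log^2K}+CK\al Y .
\end{equation}

\emph{(3) The bulk term.}
Let $z=\tr A$, and let $\psi(0)=0$, $\psi'(z)=\min(z,\Lambda)$. Then
\begin{align*}
\frac12\frac d{ds}\|z-\pi\|_2^2
&=-\int\psi'(z)(v_s\cdot\na z+\tr A^2)\\
&=\int\big(z\psi(z)-z^2\psi'(z)+2\psi'(z)j(A)\big).
\end{align*}
Where $z<0$ or $|A|\le K\al$, the integrand is at most $CK\al|A|^2$. Elsewhere
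$\psi\le z\psi'$ and $j(A)\le j(A+\al\Id)$, so it is at most
$2\Lambda j(A+\al\Id)$. By \eqref{llog} and $\theta\Lambda\le P$, the integral is
at most $CK\al Y+CPY/(\theta\log K)$. Together with \eqref{dY} and Young's
inequality this proves \eqref{bur2}.
\end{proof}

\subsection{The scheme}
Fix $\kappa\in(0,1]$ with $\kappa(E(0)+6)\le\eta$. Put
$\mathcal A_0=E(0)/\kappa+4$, and fix
\[
M>p\big(e^{3\mathcal A_0}\|\rho_0\|_\infty\big)+e^{4\mathcal A_0}\|H_0\|_\infty^2 .
\]
Divide $[0,1]$ into equal intervals whose length $\tau$ is small in terms of
$\kappa,M,\mu$ and $E(0)$ only. On each interval $I=[t_0,t_0+\tau]$ in turn we
shall construct a motion, whose velocity is a trigonometric polynomial, such
that for $t\in I$
\begin{gather}
E(t)+\int_{t_0}^t\Big(\frac\mu2\|\na u\|_2^2+\kappa\al(u)\Big)ds
 \le E(t_0)+4\kappa\tau,\label{ga}\\
\E(t)\le\E(t_0)+\frac{\kappa\mu}2\int_{t_0}^t\|\na u\|_2^2\,ds+2\kappa\tau,
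\qquad [F(t)]\le4\kappa.\label{gb}
\end{gather}
Summation of \eqref{ga} gives
\begin{equation}\label{gc}
\int_0^t\Big(\frac\mu2\|\na u\|_2^2+\kappa\al(u)\Big)ds\le E(0)+4\kappa .
\end{equation}
Summation of \eqref{gb} then gives Proposition \ref{Papp}.

Suppose the motion has been built up to $t_0$. Let $X_n$ be the space of vector
trigonometric polynomials of degree at most $n$ in each variable, with $n$ so
large that $u(t_0)\in X_n$. Let $J_n$ be convolution with the Fej\'er kernel. It
takes values in $X_n$ and is an average of translations.

Choose a smooth convex $h$ with $h=0$ on $(-\infty,0]$ and $h'=1$ on
$[1,\infty)$. Choose a smooth $\al_0\ge0$ on $I$ with
$\al_0(t_0)=\al(u(t_0))+1$ and $\int_I\al_0\le\tau$. Define
\[
\Phi(t,v)=V(v)+\kappa h\big(\al(v)-\al_0(t)\big).
\]
On the finite-dimensional space $X_n$, convolve $V$ and $\al$ with a mollifier
that is radial for the $L^2$ norm and supported in $\{\|v\|_{C^2}\le1/n\}$. Call
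the results $V_n$ and $\al_n$, and let $\Phi_n=V_n+\kappa h(\al_n-\al_0)$. Then
$|\al_n-\al|\le1/n$. The function $\Phi_n-\frac\mu2\|\na v\|_2^2$ is smooth,
convex in $v$, and invariant under translations and under addition of constants.
A prime denotes the derivative in $v$. By \eqref{Vp} and the sublinearity
of $\al$,
\begin{equation}\label{small}
\Phi_n'(v)\varphi\le\int Lv\cdot\varphi+3(\lambda+\mu)\theta+\kappa
\qquad(\varphi\in\M\cap X_n).
\end{equation}

Let $\chi$ be smooth with $0\le\chi\le1$, $\chi=0$ on $[0,\frac14]$ and $\chi=1$
on $[\frac12,\infty)$. We seek $u(t)\in X_n$ such that
\begin{equation}\label{gal}
\int g\cdot\varphi+\Phi_n'(u)\varphi=0\quad\text{for all }\varphi\in X_n,
\end{equation}
where $\rho,H,w$ are transported by $u$ as in Lemma \ref{Ltr}, and
\[
g=\rho\dot u+\Dv\tilde\sigma,\qquad
\tilde\sigma=\chi(w)\sigma+(1-\chi(w))M\Id .
\]
Since $\rho>0$, \eqref{gal} can be solved for $u_t$. The contraction principle
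gives a smooth local solution, which continues as long as $u$ is bounded in
$X_n$. Constant test functions show that it is a motion.

Differentiating the constant function $y\mapsto\Phi_n(u(\cdot+y))$ twice gives
\[
\Phi_n'(u)(-\Delta u)=\sum_k\Phi_n''(u)[\partial_ku,\partial_ku]
\ge\mu\|\na^2u\|_2^2 .
\]
Consequently
\begin{equation}\label{H2}
\mu\|\na^2u\|_2\le\|g\|_2 .
\end{equation}
At $t=t_0$ the factor $h'$ vanishes. Since $|\na\pi(v)|\le|\na\Dv v|$, the
functional $\Phi_n'(u(t_0))$ is bounded in $L^2$. Testing \eqref{gal} with
$u_t$, we see that $\|u_t(t_0)\|_2$ and $\|g(t_0)\|_2$ are bounded independently
of $n$.

\subsection{Uniform estimates}
We shall fix $K$, then a large number $\N$, and then $n$. We work on the largest
interval $[t_0,t_*]\subset I$ on which the solution exists and
\begin{equation}\label{boot}
p+\tfrac12|H|^2\le M,\qquad B(u)+\|g\|_2\le\N .
\end{equation}
Here $o(1)$ denotes terms that tend to zero as $n\to\infty$, uniformly in $t$,
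for fixed $K$ and $\N$.

\emph{(1) The energy.}
The eigenvalues of $\sigma$ are $p\pm\frac12|H|^2$. By \eqref{boot} and
\eqref{vol},
\begin{equation}\label{over}
\tilde\sigma-\sigma\ge0,\qquad
\|\tilde\sigma-\sigma\|_2\le C_0M\int_{t_0}^t\|\na u\|_2\,ds
\end{equation}
with an absolute constant $C_0$. By convexity,
$\al_n'(u)u\ge\al_n(u)-\al_n(0)\ge\al(u)-2/n$. Testing \eqref{gal} with $u$ and
using \eqref{en} and \eqref{Vp}, we get
\begin{multline}\label{en2}
\frac{dE}{dt}+\mu\|\na u\|_2^2+(\lambda+\mu)\big(\|\Dv u\|_2^2-P(u)\big)
+\kappa h'\al(u)\\
\le\int(\tilde\sigma-\sigma):\na u+o(1).
\end{multline}
By \eqref{over}, the time integral of the right side is at most
$\frac{\kappa\mu}2\int_{t_0}^t\|\na u\|_2^2+o(1)$, provided
$C_0M\tau\le\kappa\mu/2$. Since $h'\al(u)\ge\al(u)-\al_0-2$ and
$P\le\|\Dv u\|_2^2$, we obtain \eqref{ga}, and hence \eqref{gc}, up to $t_*$. By
\eqref{sup} and the choice of $M$, the first inequality in \eqref{boot} is
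strict.

From now on $C$ may depend on $\kappa,M,\al_0$ and the state at $t_0$, but not
on $K,\N,n$. We have $w+\rho+|H|\le C$ and $\int_{t_0}^{t_*}B(u)\,dt\le C$, and
\begin{equation}\label{sig}
|\dot{\tilde\sigma}|\le C|\na u|,\qquad\|\na\tilde\sigma\|_2^2\le C\Z .
\end{equation}
The last bound holds because $\tilde\sigma$ is constant where $w\le\frac14$.

\emph{(2) The convective term.}
The field $u\cdot\na u$ is not an admissible test function, so we use convexity.
Fix $t$ and let $v_s$ be as in Lemma \ref{Lbur} with $v=u(t)$. In this step
$O(\cdot)$ may depend on $K$ and $\N$, but not on $n$ or $t$. By \eqref{H2}, $u$
is bounded in $H^2$. For small $s$ we have $\|v_s\|_\infty=\|u\|_\infty$ and, by
\eqref{bur1}, $\|\na v_s\|_2^2\le\|\na u\|_2^2+O(s)$. Hence $\|v_s-u\|_2=O(s)$ and
\[
\|\na(v_s-u)\|_2^2=\|\na v_s\|_2^2-\|\na u\|_2^2+2\int\Delta u\cdot(v_s-u)=O(s).
\]
It follows that $P(v_s)=P(u)+O(s^{1/2})$ and $B(v_s)\le B(u)+O(s)$. Also
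$\|v_s\cdot\na v_s-u\cdot\na u\|_2=O(s^{1/2})$, so that
\[
\|J_nv_s-u+s\,u\cdot\na u\|_2=O(s^{3/2})+o(1).
\]
Jensen's inequality gives $\Phi(J_nv_s)\le\Phi(v_s)$. By \eqref{gal} and the
convexity of $\Phi_n$,
\begin{align*}
s\int g\cdot(u\cdot\na u)&=\Phi_n'(u)(J_nv_s-u)+O(s^{3/2})+o(1)\\
&\le\Phi(v_s)-\Phi(u)+O(s^{3/2})+o(1).
\end{align*}
Apply Lemma \ref{Lbur}, divide by $s$, and take $s$ small and then $n$ large.
Since $B\ge1$, the remainders are absorbed, and
\begin{equation}\label{conv}
\int g\cdot(u\cdot\na u)\le-cK^2P(u)^2+\frac{CK^2}{\log^2K}B(u)^2 .
\end{equation}

\emph{(3) The material derivative.}
We argue as in \cite{Ho}. By \eqref{sig} and
$\na\dot u=(\na u)^{\textstyle\cdot}+(\na u)^2$,
\[
\int g\cdot\dot u\ge\int\rho|\dot u|^2-\frac d{dt}\int\tilde\sigma:\na u
-C\|\na u\|_2^2 .
\]
By \eqref{gal}, $\int g\cdot u_t\le-\frac d{dt}\Phi_n(t,u)+C$. Let
$\B=\Phi_n(t,u)-\int\tilde\sigma:\na u+C_1$, with $C_1$ so large that $\B\ge1$
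and $\B$ is comparable to $B(u)$. Adding \eqref{conv}, we find
\begin{equation}\label{hoff}
\frac{d\B}{dt}+\int\rho|\dot u|^2+cK^2P(u)^2\le\frac{CK^2}{\log^2K}\B^2 .
\end{equation}
Divide by $\B$ and use $\B(t_0)+\int\B\,dt\le C$. This gives
$\int P^2/\B\,dt\le C/\log^2K$, and so $\int P\,dt\le C/\log K$ by the
Cauchy--Schwarz inequality. We fix $K$ so large that
\begin{equation}\label{K}
(\lambda+\mu)\int_{t_0}^{t_*}P(u)\,dt\le\kappa\tau,\qquad
3(\lambda+\mu)\theta\le\kappa .
\end{equation}
From here on $C$ may depend on $K$. By \eqref{hoff} and Gronwall's inequality,
$B(u)\le C$ and $\iint\rho|\dot u|^2\le C$. In particular $\|u\|_\infty\le C$.
By \eqref{grad}, \eqref{H2} and \eqref{sig},
$\Z'\le C\Z+C\int\rho|\dot u|^2$, and so $\Z\le C$.

\emph{(4) The time derivative.}
Let $X=\|\sqrt\rho\,u_t\|_2$. The bounds just obtained give
\[
\|\tilde\sigma_t\|_2\le C,\qquad
\|\na u\|_4^2\le C\|u\|_\infty\|\na^2u\|_2\le C\|g\|_2\le C(1+X).
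\]
As in \cite{CK}, differentiate \eqref{gal} in time and take $\varphi=u_t$:
\begin{multline*}
\frac12\frac{d}{dt}X^2+\Big(\frac d{dt}\Phi_n'(t,u)\Big)u_t\\
=\int\tilde\sigma_t:\na u_t-\int\rho u\cdot\na(\dot u\cdot u_t)
-\int\rho\,u_t\cdot\D u\,u_t .
\end{multline*}
The right side is at most $C(1+X)\|\na u_t\|_2+C(1+X^2)$. By convexity, with
$\zeta=\al_n'(u)u_t$,
\[
\Big(\frac d{dt}\Phi_n'(t,u)\Big)u_t
\ge\mu\|\na u_t\|_2^2+\kappa h''\,\zeta\Big(\zeta-\frac{d\al_0}{dt}\Big)
\ge\mu\|\na u_t\|_2^2-C .
\]
Hence $X\le C$, and $B(u)+\|g\|_2\le C$. This constant does not depend on $\N$
or $n$. Choose $\N$ larger than it, and then $n$ large. Both inequalities in
\eqref{boot} are strict, so $t_*=t_0+\tau$.

\emph{(5) The residual.}
The first part of \eqref{gb} follows from \eqref{en2} and \eqref{K}. We have
$F=g+Lu-\Dv(\tilde\sigma-\sigma)$, and $g+Lu$ is bounded in $L^2$. By Lemma
\ref{Lmon}, $J_n\varphi\to\varphi$ in $L^2$ uniformly for $\varphi\in\M$. Also
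$J_n\varphi\in\M\cap X_n$. Using $\tilde\sigma-\sigma\ge0$, \eqref{gal},
\eqref{small} and \eqref{K}, we get
\begin{align*}
-\int F\cdot\varphi
&\le-\int(g+Lu)\cdot J_n\varphi+\int\tr(\tilde\sigma-\sigma)+o(1)\\
&\le2\kappa+\int\tr(\tilde\sigma-\sigma)+o(1).
\end{align*}
By \eqref{over} and \eqref{gc}, the last integral is at most
$C_0M(6\tau(E(0)+4)/\mu)^{1/2}$, which is at most $\kappa$ for small $\tau$.
This proves \eqref{gb} and completes the proof of Proposition \ref{Papp}. \qed

\section{From Approximate Solutions to Weak Solutions}

We measure the distance between two triples on an interval $I$ by
\[
\sup_{t\in I}\big(\|\hat\rho-\rho\|_\infty+\|\hat u-u\|_\infty
+\|\na\hat u-\na u\|_2+\|\hat H-H\|_1\big).
\]

\subsection{Oscillations carried by the flow}
Take a motion on $I$ and a smooth symmetric $R$ with $F+\Dv R=0$. Let $O$ be an
open subset of the interior of $I\times\T^3$. Let $\phi\in C^\infty(O;\R^m)$
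satisfy $\dot\phi=0$, with $\na\phi_1,\dots,\na\phi_m$ linearly independent. A
\emph{profile} is a function $f(t,x,y)\in C_c^\infty(O\times\T^m)$. Dots and
$x$-derivatives of profiles are taken at fixed $y$. Expanding in a Fourier series
in $y$ and integrating by parts in $x$, one gets, for every $k$ and uniformly
in $t$,
\begin{equation}\label{avg}
\int f(t,x,N\phi)\,dx=\int\!\!\int_{\T^m}f(t,x,y)\,dy\,dx+O(N^{-k}).
\end{equation}

\begin{Lemma}\label{Losc}
Let $W$ be a vector profile and $Z$ a symmetric matrix profile, both of mean
zero in $y$, with
\[
W\cdot\na\phi_i=0\quad(1\le i\le m),\qquad\sum_i\partial_{y_i}Z\,\na\phi_i=0 .
\]
Put $G=\sum_i\partial_{y_i}W\otimes\na\phi_i$ and
$W^\circ=\dot W-(W\cdot\na)u$. For large $N$ there are diffeomorphisms $\Psi_t$,
equal to the identity near the ends of $I$, whose push-forward \eqref{push} is a
motion. There is also a smooth symmetric $\hat R$ with $\hat F+\Dv\hat R=0$.
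With all profiles evaluated at $y=N\phi$, we have uniformly as $N\to\infty$
\begin{gather}
\Psi=x+o(1),\qquad\na\Psi=\Id+G+o(1),\qquad(\na\Psi)^{-1}=\Id-G+o(1),\notag\\
\hat\rho=\rho+o(1),\qquad\hat u=u+o(1),\qquad\hat H=H+GH+o(1),\notag\\
\na\hat u=\na u+\sum_i\partial_{y_i}W^\circ\otimes\na\phi_i+o(1),\label{o1}\\
\hat R=R+Z-(\hat\sigma-\sigma)+\Ss(\hat u-u)+o(1),\label{o2}\\
\hat E+\int\tr\hat R=E+\int\tr R+o(1).\label{o3}
\end{gather}
Moreover $N\phi\circ\Psi=N\phi+o(1)$ locally uniformly in $O$.
\end{Lemma}

\begin{proof}
Let $\Psi=x+N^{-1}W(t,x,N\phi)-c_N(t)$, with $c_N$ chosen so that
$\int\rho(\Psi-x)=0$. By \eqref{avg}, $c_N=O(N^{-2})$ in $C^2(I)$. We have
$\na\Psi=\Id+G+O(N^{-1})$ and $G^2=0$, so $\det\na\Psi=1+O(N^{-1})$. Thus $\Psi$
is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism.
By \eqref{push2} the total momentum is unchanged.

Since $W\cdot\na\phi_i=0$, we have $N\phi\circ\Psi=N\phi+O(N^{-1})$. So
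composition with $\Psi^{\pm1}$ changes an evaluated profile by $O(N^{-1})$. Since
$\dot\phi=0$,
\[
\dot\Psi=u+N^{-1}\dot W-c_N',\qquad\ddot\Psi=\dot u+O(N^{-1}).
\]
The formulas for $\hat\rho,\hat u,\hat H$ follow. Next,
\[
\na\hat u\circ\Psi=\Big(\na u+\sum_i\partial_{y_i}\dot W\otimes\na\phi_i\Big)
(\Id-G)+o(1),
\]
and $G^\top\na\phi_i=0$, which gives \eqref{o1}.

Let $R_1=R+Z-(\hat\sigma-\sigma)+\Ss(\hat u-u)$. By the condition on $Z$,
\[
\hat F+\Dv R_1=\hat\rho\,\ddot\Psi\circ\Psi^{-1}-\rho\dot u+(\Dv_xZ)(t,x,N\phi).
\]
This has mean zero and is bounded. By \eqref{avg} it tends weakly to zero,
uniformly in $t$. Hence $\hat R=R_1-\mathcal R(\hat F+\Dv R_1)$ satisfies
\eqref{o2}. Finally, $\tr\sigma=3p+\frac12|H|^2$, $\int\tr\Ss(\hat u-u)=0$ and
$\int\tr Z=o(1)$, which gives \eqref{o3}.
\end{proof}

\subsection{Converting stress into magnetic energy}
In the next statement $\iint$ is the integral over $I\times\T^3$.

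\begin{Proposition}\label{Pstep}
Let $(\rho,u,H,R)$ be a subsolution on $I$ and let $\eta>0$. There is a
subsolution $(\hat\rho,\hat u,\hat H,\hat R)$ whose motion is within distance
$\eta$ of the given one and agrees with it near the ends of $I$, such that
\begin{gather}
\hat\E+\int\tr\hat R=\E+\int\tr R\quad\text{on }I,\label{s1}\\
\iint|\hat H-H|^2\le\iint\tr R,\qquad
\iint\tr\hat R\le\frac{299}{300}\iint\tr R.\label{s2}
\end{gather}
\end{Proposition}

\begin{proof}
\emph{(1) Localization.}
Let $(t_*,x_*)$ be an interior point where $H\ne0$, and put
$r=\frac1{16}\tr R(t_*,x_*)$. Near a top eigenvector of $R(t_*,x_*)$ there is a
unit vector $e$, not parallel to $H(t_*,x_*)$, with
$R(t_*,x_*)>4r\,e\otimes e$. Take Cartesian coordinates $z_1,z_2,z_3$ at time
$t_*$, with third axis $e$ and with $H\cdot\na z_1\ne0$ at $x_*$. Extend them
locally by $\dot z_i=0$. Define $\xi$ by $\xi\cdot\na z_i=\delta_{i3}$, and let
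$n=\xi/|\xi|$. Then $\dot\xi=(\xi\cdot\na)u$, and there are smooth $k_1,k_2$ with
\begin{equation}\label{k}
\xi/|\xi|^2=\na z_3+k_1\na z_1+k_2\na z_2 .
\end{equation}
On the closure of every sufficiently small space-time ball $O$ about
$(t_*,x_*)$,
\[
r\,n\otimes n\le\tfrac14R,\qquad8r\le\tr R\le32r,\qquad H\cdot\na z_1\ne0 .
\]
Since $H\ne0$ a.e., Vitali's theorem gives finitely many disjoint balls of this
kind that carry at least half of $\iint\tr R$. We treat them simultaneously and
omit the index of the ball. Choose $\psi_0,\psi_1,\psi_2\in C_c^\infty(O;[0,1])$
such that $\psi_{i+1}=1$ near the support of $\psi_i$ and
$\iint\psi_0^2\ge\frac12|O|$. Summing over the balls,
\begin{equation}\label{frac}
\frac1{128}\iint\tr R\le\iint r\psi_0^2\le\frac18\iint\tr R .
\end{equation}

We shall choose, in this order, $\Gamma$ large, $\delta$ small, $N$ large and
$N'$ large. The constants $c,C$ depend on none of them, and $C_\Gamma$ depends
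on $\Gamma$ only. The symbol $o(1)$ denotes terms made uniformly small by the
choice of $N$ and then $N'$.

\emph{(2) Thin tubes.}
Let $\vartheta$ be an even cutoff with $0\le\vartheta\le1$, equal to $1$ on
$[-1,1]$ and supported in $(-2,2)$. Let $0\le f_1\in C_c^\infty((-1,1)^2)$ have
$L^2$ norm $1$. On $\T^2=[-\frac12,\frac12]^2$ put
\[
f=\delta^{-1}f_1(y/\delta),\qquad
g_i=y_i\,\vartheta(y_1/\delta)\vartheta(y_2/\delta),\qquad
\varsigma_i=\vartheta\big(y_i/(2\delta)\big).
\]
Then $f^2$ has mean $1$, $g_i$ has mean zero, $|\na_yg_i|\le C$, and
$\varsigma_i$ has mean $\bar\varsigma\le8\delta$. Let $\Pi_i$ be the orthogonal
projection onto $(\na z_i)^\perp$, so that $\Pi_1+\Pi_2\ge c\Id$. Apply Lemma
\ref{Losc} with frequency $N$, phase $\phi=(z_1,z_2)$, and
\begin{gather*}
W=\psi_1\big((\Gamma-k_1)g_1-k_2g_2\big)\xi,\\
Z=r\psi_1(f^2-1)\,n\otimes n
+\delta^{-1/2}\psi_2\sum_{i=1}^2(\varsigma_i-\bar\varsigma)\Pi_i .
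\end{gather*}
Call the result $(\rho_1,u_1,H_1,R_1)$. From now on $f$ means $f(N\phi)$.

Let $U=\{\psi_2=1,\ N\phi\in[-2\delta,2\delta]^2+\mathbb Z^2\}$. By \eqref{avg},
the time slices of $U$ have measure at most $C\delta^2+o(1)$. By Lemma \ref{Losc},
\begin{equation}\label{first}
|H_1-H|+|\na u_1-\na u|\le C_\Gamma1_U+o(1).
\end{equation}
On $U$ the second term of $Z$ dominates the stress errors caused by
\eqref{first}, and everywhere it is at least $-16\delta^{1/2}\Id$. So for small
$\delta$ and large $N$, \eqref{o2} gives
\begin{equation}\label{R1}
R_1\ge\tfrac12R+r\psi_1f^2\,n\otimes n+c\,\delta^{-1/2}1_U\Id .
\end{equation}

Let $O'\subset U$ be the set of interior points of $\{\psi_1=1\}$ at which
$N\phi\in(-\delta,\delta)^2+\mathbb Z^2$. There
\[
G=\xi\otimes\big((\Gamma-k_1)\na z_1-k_2\na z_2\big),\qquad
\partial_{y_i}W^\circ=-\dot k_i\,\xi .
\]
The function $\Theta=(z_3+\Gamma z_1)\circ\Psi^{-1}$ is transported by $u_1$. Put
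$q=H\cdot\na(z_3+\Gamma z_1)$. By \eqref{k}, \eqref{push} and \eqref{o1}, on $O'$
\begin{equation}\label{core}
\na\Theta=\xi/|\xi|^2+o(1),\qquad H_1\cdot\na\Theta=q+o(1),\qquad|\na u_1|\le C .
\end{equation}
Also $|q|\ge c\Gamma$ and $|\dot q|\le C\Gamma$. Thus, inside the tubes, the
level sets of $\Theta$ are material, are orthogonal to the axis, and are crossed
by a strong field.

\emph{(3) Circularly polarized waves.}
In this step dots refer to $u_1$. On $O'$ let $e_0,e_1,e_2$ be obtained from
$\na\Theta,\na z_1,\na z_2$ by the Gram--Schmidt process. Then $e_0=n+o(1)$.
Since $(\na\Theta)^{\textstyle\cdot}=-\na u_1^\top\na\Theta$, \eqref{core} gives
$|\dot e_i|\le C$. The function
\[
b=\big(\sqrt r\,\psi_0f/q\big)\circ\Psi^{-1}
\]
has compact support in $O'$ for large $N$. Since $f$ is transported by $u$,
\eqref{push2} gives $|b|+|\dot b|\le Cf/\Gamma+o(1)$. By \eqref{core},
\[
\beta:=b\,H_1\cdot\na\Theta=\sqrt r\,\psi_0f+o(1).
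\]
For $y\in\T$ put
\begin{gather*}
\mathbf m=e_1\cos2\pi y+e_2\sin2\pi y,\qquad\Pi=\Id-e_0\otimes e_0,\\
T=(H_1\cdot\mathbf m)\Id-H_1\otimes\mathbf m-\mathbf m\otimes H_1 .
\end{gather*}
Apply Lemma \ref{Losc} to $(\rho_1,u_1,H_1,R_1)$ on $O'$, with frequency $N'$,
phase $\Theta$, and
\[
W_1=\frac b{2\pi}(e_1\sin2\pi y-e_2\cos2\pi y),\qquad
Z_1=\beta^2\big(\tfrac12\Pi-\mathbf m\otimes\mathbf m\big)+\beta\,\Pi T\Pi .
\]
Both profiles have mean zero, $W_1\cdot e_0=0$ and $Z_1e_0=0$. Call the result
$(\hat\rho,\hat u,\hat H,R_2)$. Then
\begin{equation}\label{second}
\hat H=H_1+\beta\mathbf m+o(1),\qquad
\na\hat u=\na u_1+\partial_yW_1^\circ\otimes\na\Theta+o(1),
\end{equation}
and $|\partial_yW_1^\circ|\le Cf/\Gamma+o(1)$. Moreover
$W_1^\circ\cdot\na\Theta=(W_1\cdot\na\Theta)^{\textstyle\cdot}=0$, so the
increment of the velocity gradient is trace free up to $o(1)$.

The increment of $\sigma$ is
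$\beta^2(\frac12\Id-\mathbf m\otimes\mathbf m)+\beta T+o(1)$. The matrix
$\beta(T-\Pi T\Pi)$ has the form $e_0\otimes v+v\otimes e_0$, and so does the
increment of $\Ss$ up to $o(1)$. Therefore \eqref{o2} reads
\[
R_2=R_1-\tfrac12\beta^2e_0\otimes e_0+e_0\otimes v+v\otimes e_0+o(1),\qquad
|v|\le C_\Gamma f+o(1),
\]
where $\beta$ and $v$ vanish outside $O'$. By Young's inequality,
\[
R_2\ge R_1-1_{O'}\big(rf^2\,n\otimes n+C_\Gamma\Id\big)-o(1)\Id .
\]
In view of \eqref{R1}, $R_2\ge\frac14R$ if $\delta$ is small and $N,N'$ are
large.

\emph{(4) Estimates.}
By \eqref{avg}, \eqref{first} and \eqref{second}, uniformly in $t$,
\begin{gather*}
\|\na\hat u-\na u\|_2\le C/\Gamma+C_\Gamma\delta+o(1),\qquad
\|\hat H-H-\beta\mathbf m\|_2\le C_\Gamma\delta+o(1),\\
\|\beta\|_1\le C\delta+o(1),\qquad\|\beta\|_2^2=\int r\psi_0^2+o(1).
\end{gather*}
So the distance between the two motions is as small as we please. Both
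$\|\hat H-H\|_2^2$ and $\|\hat H\|_2^2-\|H\|_2^2$ are arbitrarily close to
$\int r\psi_0^2$. By \eqref{o3}, $\int\tr R_2$ is arbitrarily close to
$\int\tr R-\frac12\int r\psi_0^2$, and \eqref{s1} holds for $R_2$ up to a smooth,
uniformly small error. Remove this error by setting $\hat R=R_2+c(t)\Id$. Then
$\hat R>0$, and \eqref{s2} follows from \eqref{frac}.
\end{proof}

\subsection{Passing to the limit}

\begin{Proposition}\label{Plim}
Take a piecewise motion on $[0,\infty)$ with successive pieces $I_0,I_1,\dots$.
Let $\eta_j>0$, $d>0$ and $\ell_j$ be numbers with
\[
\E(t)+[F(t)]\le\ell_j-d\quad\text{on }I_j .
\]
There is a global weak solution with the same data that satisfies \eqref{reg}
and is within distance $\eta_j$ of the motion on $I_j$. For this solution
$\E\le\ell_j$ on $I_j$, with equality a.e. Its restriction to $I_0$ can be
chosen independently of $\ell_1,\ell_2,\dots$.
\end{Proposition}

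\begin{proof}
First take one subsolution on an interval $I$, and let $e=\E+\int\tr R$. Iterate
Proposition \ref{Pstep}, with distances whose sum is small and less than
$\frac12\min\rho$. The resulting subsolutions $(\rho_k,u_k,H_k,R_k)$ all have the
same $e$ and the same states at the ends of $I$. The functions $\rho_k,u_k$
converge uniformly, with a positive limit density. The $u_k$ converge in
$C(I;H^1)$. The $H_k$ are bounded in $L^\infty(I;L^2)$ and converge in
$C(I;L^1)$.

By \eqref{s2}, $R_k\to0$ in $L^1(I\times\T^3)$ at a geometric rate, and $H_k$
converges in $L^2(I\times\T^3)$. So every term in \eqref{sub}, in the induction
equation and in the renormalized continuity equation passes to the limit. The
limit solves \eqref{mhd} on $I$. It satisfies $\E=e$ a.e., and $\E\le e$
everywhere by weak lower semicontinuity.

Now treat $I_0,I_1,\dots$ in turn. Choose the distances so small that the
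dissipation accumulated before $I_j$ exceeds that of the given motion by a
number $\epsilon_j$ with $|\epsilon_j|<d$. On $I_j$ apply Lemma \ref{Lpos} with
$m=\ell_j-\E-\epsilon_j$, and then the construction above. The pieces agree at
the junctions, so together they form a global weak solution.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
A Galilean transformation changes $\E$ by a constant, so assume
$\int\rho_0u_0=0$. Let
\[
g_0=-u_0\cdot\na u_0-\rho_0^{-1}\big(\Dv\sigma|_{t=0}+Lu_0\big)
\]
be the value of $u_t(0)$ required by \eqref{mhd}. If $u_0=0$ and $g_0=0$, the
data form a steady solution and we are done. Otherwise we first remove a little
energy. Let $\delta\in(0,1)$ be small.

If $u_0\ne0$, take the motion generated by $v=u_0+t(g_0-\delta u_0)$. Then
$F(0)=-\delta\rho_0u_0$, and by \eqref{work},
$d\E/dt=-\delta\int\rho_0|u_0|^2+O(t)$. If $u_0=0$, take $v=(1-\delta)tg_0$. Then
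$F(0)=-\delta\rho_0g_0$ and
$d\E/dt=-\delta(1-\delta)t\int\rho_0|g_0|^2+O(t^2)$. In both cases we can choose
$\delta$, and then $t_1\in(0,\varepsilon)$, so that
\[
\E+[F]<E(0)+\varepsilon\quad\text{on }I_0=[0,t_1],\qquad\E(t_1)<E(0).
\]
These strict inequalities persist if we add $(t/t_1)(J_nv(t_1)-v(t_1))$ to $v$
with $n$ large. So we may assume that $u(t_1)$ is a trigonometric polynomial.

Apply Proposition \ref{Papp} on successive unit intervals, with tolerances whose
sum is sufficiently small. This extends the motion to $[0,\infty)$ with
$\sup_{t>t_1}(\E+[F])<E(0)$. Proposition \ref{Plim}, with
$\ell_0=E(0)+\varepsilon$ and $\ell_j=E(0)$ for $j\ge1$, gives the solution. \qed

\subsection{Proof of Theorem \ref{T2}}
Regular data in which $u_0$ and $H_0$ are trigonometric polynomials are dense in
the energy space. Fix such data, with energy $E_0$, and let $\eta>0$. Proposition
\ref{Papp} gives a piecewise motion on $[0,\infty)$ with $\E+[F]\le E_0+\eta$.
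Apply Proposition \ref{Plim} with $d=\eta$ and
\[
\ell_0=E_0+3\eta,\qquad\ell_1=\ell_2=\dots=\ell\in[E_0+2\eta,E_0+3\eta].
\]
We obtain solutions that coincide on $I_0$ and are different for different
$\ell$.

Let $t_0$ be an interior point of $I_0$ with $\E(t_0)=\ell_0$; almost every point
of $I_0$ qualifies. With $t_0$ as the new origin of time, all these solutions
have the same data and satisfy \eqref{sei}. As $t_0\to0$ through such points,
$(\rho,u)(t_0)\to(\rho_0,u_0)$ uniformly, $H(t_0)\to H_0$ weakly in $L^2$, and
$E(t_0)\to E_0+3\eta$. Hence $\|H(t_0)-H_0\|_2^2\to6\eta$. Since $\eta$ is
arbitrary, the theorem follows. \qed

\section{Large-Time Behavior of Weak Solutions}

We finally prove Theorem \ref{T3}. The time-independent triple $(\rho_s,0,H_s)$
is a motion. Denote its energy by $E_s$ and its residual by $F_s$. Apply
Proposition \ref{Plim} with $I_j=[j,j+1]$ and
\[
\ell_j=\ell=E_s+[F_s]+1 .
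\]
Choose $\eta_j\to0$ so small that the total dissipation $D_\infty$ of the
solution is less than $1$. Then $(\rho,u)\to(\rho_s,0)$ uniformly. Also
$H\to H_s$ in $L^1$, and hence in $L^q$ for every $q<2$.

Since $\E(t)=\ell$ for a.e.\ $t$, along a set of times of full measure
\[
\tfrac12\|H(t)\|_2^2-\tfrac12\|H_s\|_2^2\to\ell-E_s-D_\infty>0 .
\]
So $H(t)$ does not converge in $L^2$. Moving the origin of time to a point where
$\E=\ell$ gives a finite energy weak solution satisfying \eqref{sei}. This proves
Theorem \ref{T3}. \qed

\begin{Remark}
If $H_s$ is a nonzero constant and $\rho_s$ is not constant, the limit is not a
magnetostatic equilibrium, although the fluid comes to rest. Thus the energy
inequality alone does not imply magnetic relaxation of the kind proposed by
Moffatt \cite{Mo}.
\end{Remark}

\end{document}
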